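\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title[Boundary regularity for Griffith minimizers]
{Boundary Regularity for Planar Griffith Minimizers with Arbitrary Elastic Moduli}
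\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^2$ be a linearly elastic body whose displacement is prescribed on a $C^2$ part $\Gamma$ of its boundary. We prove that every minimizer of the Griffith fracture energy is regular near every point of $\Gamma$: the crack is locally either empty or a single $C^{1,1}$ arc tangent to $\Gamma$, and the displacement gradient is bounded. The elasticity tensor may be anisotropic, and nothing is assumed about the topology of the crack. This settles the Dirichlet boundary regularity problem for the planar Griffith energy, whose answer was known only in the scalar Mumford--Shah case. The proof adapts the boundary stress measure introduced by Dai, Fu, Wang, and Wang for nematic liquid crystals.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Variational setting}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain filled with a brittle elastic material. The energetic description of cracks goes back to Griffith~\cite{Gri}, and its formulation as a minimum problem to Francfort and Marigo~\cite{FM}. A state consists of a displacement $u$ and a crack $K$. Its energy in a set $A$ is
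\[
\G(u,K;A):=\int_{A\setminus K}Q(e(u))\,dx+\HH(K\cap A),
\qquad e(u):=\tfrac12(\nabla u+\nabla u^T).
\]
Here $Q(\xi)=\C\xi:\xi$ is any positive definite quadratic form on symmetric $2\times2$ matrices, and $\C$ is the associated symmetric tensor.

Let $\Gamma\subset\partial\Omega$ be relatively open and of class $C^2$, and let $g\in C^2(\R^2;\R^2)$. We prescribe $u=g$ on $\Gamma$ and leave the rest of the boundary free. To do so, fix a bounded open set $\Omega'\supset\Omega$ with $\Omega'\cap\partial\Omega=\Gamma$, and define
\[
\mathcal A_g:=\bigl\{(u,K):\ K\subset\Omega\cup\Gamma\text{ closed in }\Omega',\ \
u\in H^1_{\loc}(\Omega'\setminus K;\R^2),\ \ u=g\text{ in }\Omega'\setminus\overline\Omega\bigr\}.
\]
The crack may run along $\Gamma$. The body is then debonded there, and the debonded length is paid for. A \emph{minimizer} is a pair $(u,K)\in\mathcal A_g$ that minimizes $\G(\cdot\,,\cdot\,;\Omega')$ and is \emph{reduced}, meaning that $K$ is the support of $\HH\llcorner K$. Reduction only discards a null set.

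Chambolle and Crismale~\cite{CC}, building on the interior results of~\cite{CFI,CCI}, proved that minimizers exist and that their cracks satisfy a lower density bound up to $\Gamma$. That bound allows a crack to end on $\Gamma$, to cross towards it at an angle, or to have infinitely many pieces accumulating on it. We determine what actually happens.

\subsection{Previous results and the boundary problem}

For scalar $u$, the energy becomes the Mumford--Shah functional; see Bonnet~\cite{Bon} and David~\cite{Dav}. Its planar theory is now complete. The interior conjecture was solved in~\cite{Dea3,OAI}. At a Dirichlet boundary, Deangelis proved an $\eps$-regularity theorem~\cite{Dea1} and then classified the blow-ups~\cite{Dea2}. These two papers are the closest earlier work.

Much less is known in linear elasticity. There is no maximum principle, no truncation argument, and no coarea formula, and the energy does not control the rotations. Babadjian, Iurlano, and Lemenant~\cite{BIL} proved partial regularity for connected cracks, and Friedrich, Labourie, and Stinson~\cite{FLS} removed the connectedness assumption. Labourie and Lemenant~\cite{LL} developed a compactness theory. In 2026, Labourie, Lamberti, and Lemenant~\cite{LLL} proved integrability of the full gradient, and Labourie, Lemenant, and Nahon~\cite{LLN} studied connected cracks by means of a monotonicity formula. To our knowledge, these are all interior results. At $\Gamma$, we know of no regularity result for the crack beyond the density bounds, not even an $\eps$-regularity theorem.

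We prove regularity at every point of $\Gamma$.

\begin{theorem}[Boundary regularity]\label{thm:main}
Let $(u,K)$ be a minimizer and let $x_0\in\Gamma$. There is a disc $B$ centered at $x_0$ such that $\nabla u\in L^\infty(B\setminus K)$ and one of the following holds.
\begin{enumerate}[label=$(\arabic*)$]
\item $K\cap B=\varnothing$.
\item In orthonormal coordinates centered at $x_0$,
\[
\Omega\cap B=\{x_2>h(x_1)\}\cap B,\qquad K\cap B=\{x_2=f(x_1)\}\cap B,
\]
where $h\in C^2$, $f\in C^{1,1}$, $f\ge h$, and $f(0)=f'(0)=h(0)=h'(0)=0$.
\end{enumerate}
\end{theorem}

Thus there are no tips, junctions, or transversal cracks on $\Gamma$. A debonded part of $\Gamma$ can end only by turning tangentially into the body. The form $Q$ need not be close to isotropic, and $K$ need not be connected.

\begin{corollary}[Where the crack can reach the boundary]\label{cor:main}
Let $\kappa$ be the curvature of $\Gamma$, with the sign that makes it non-negative for convex $\Omega$.
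\begin{enumerate}[label=$(\arabic*)$]
\item Every $x_0\in K\cap\Gamma$ satisfies $\kappa(x_0)\le Q(e(g)(x_0))$. In particular, the crack avoids every open arc of $\Gamma$ on which $\kappa>0$ and $g$ is a rigid motion.
\item If $\Gamma=\partial\Omega$, the singular points of $K$ form a compact subset of $\Omega$, and only finitely many components of $K$ meet $\partial\Omega$.
\end{enumerate}
\end{corollary}

Here a point of $K$ is singular if $K$ is not a $C^1$ graph near it, and a rigid motion is an affine map with skew-symmetric gradient. We make no claim about interior singularities, about the traction-free boundary, or about the endpoints of $\Gamma$.

\subsection{Strategy of the proof}

The main idea is due to Dai, Fu, Wang, and Wang~\cite{DFWW}, who treated three-dimensional Oseen--Frank minimizers without a monotonicity formula. At a Dirichlet boundary, inner variations are admissible in one normal direction, so they define a non-negative measure. When the energy of a ball is proportional to its radius, this measure is scale invariant. Having finite mass, it disappears from the regular part of the boundary in a scaling limit, and Cauchy uniqueness applies.

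The energy of a planar crack also grows like the radius. Pushing both the displacement and the crack into the body, we shall obtain
\begin{equation}\label{eq:key}
\int_{E\cap\Gamma\setminus K}|\nabla(u-g)|^2\,d\HH<+\infty
\qquad\text{for every compact }E\subset\Omega',
\end{equation}
however complicated $K\cap\Gamma$ may be. The integral is scale invariant. Every boundary blow-up therefore has zero Cauchy data wherever it is attached to the boundary.

Two difficulties have no counterpart in~\cite{DFWW}. First, inner variations require $\nabla u\in L^2$, whereas the energy controls only $e(u)$. Section~2 proves this integrability up to $\Gamma$. Second, unique continuation stops at the crack and reaches only the piece attached to the boundary. We show that a stress-free piece is convex, so the attached piece is a half-plane or the whole plane. Replacing a long part of its edge by two sides of a flat triangle then removes everything beyond it. The resulting classification holds also for moving centers, and it leads to the theorem.

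Several auxiliary devices are borrowed. Separating competitors are due to Bonnet~\cite{Bon}. Convexity arguments, escape paths, and length-excess estimates are familiar from the scalar theory~\cite{Dav}. The interior integrability of $\nabla u$ is due to~\cite{LLL}. The use of the Airy function for energy decay comes from~\cite{BIL}.

\section{Boundary compactness and control of rotations}

\subsection{Terminology and quoted results}

Fix a minimizer $(u,K)$ and put
\[
w:=u-g,
\]
so that $w=0$ outside $\overline\Omega$. Gradients are taken off the crack. Unless stated otherwise, constants may depend on the minimizer and on a compact set $E\subset\Omega'$ in which we work. We freely use Korn's inequality on Lipschitz domains and Schauder estimates for the Dirichlet and traction problems of linear elasticity.

Replacing $w$ by $0$ in $B_r(x)$, and $K\cap\overline{B_r(x)}$ by $\partial B_r(x)\cap\overline\Omega$, gives
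\begin{equation}\label{eq:upper}
\G(w,K;B_r(x))\le Cr\qquad\text{for }x\in E\text{ and small }r.
\end{equation}
A \emph{local minimizer} in an open set is a reduced pair that minimizes $\G$ under modifications in compactly contained discs. We use three results from the literature.

\begin{theorem}[Known results]\label{thm:known}\leavevmode
\begin{enumerate}[label=$(\mathrm{\alph*})$]
\item \emph{Lower density~\cite{CC}.} The set $K$ is rectifiable. For each compact $E\subset\Omega'$ there are $c,r_E>0$ such that $\HH(K\cap B_r(x))\ge cr$ for $x\in K\cap E$ and $r\le r_E$.

\item \emph{Interior lower semicontinuity~\cite{LL}.} If $(u_j,K_j)$ are local minimizers in an open set $V$ and $K_j\to F$ locally in the Hausdorff sense, then $\HH(F\cap V')\le\liminf_j\HH(K_j\cap V')$ for every open $V'\subset V$.

\item \emph{Interior $\eps$-regularity~\cite[Theorem~2.4]{FLS}.} There are $\eps_0,\gamma\in(0,1)$, depending only on $\C$, with the following property. Let $(u,K)$ be a local minimizer in $B_r(x)$, with $x\in K$. Take a thinnest strip that is centered on a line through $x$ and contains $K\cap B_r(x)$. Let $D^\pm$ be the two parts of the disc outside the strip. Let $a^\pm$ be the rigid motions with the same mean and mean rotation as $u$ on $D^\pm$. If the strip has half-width at most $\eps_0r$ and $|a^+-a^-|\ge\eps_0^{-1}r^{1/2}$ on $K\cap B_r(x)$, then $K$ coincides in $B_{\gamma r}(x)$ with a $C^1$ graph over some line.
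\end{enumerate}
\end{theorem}

\subsection{Strong compactness up to the Dirichlet boundary}

A \emph{blow-up sequence} consists of radii $r_j\to0$ and centers $x_j$ converging in $\Omega'$, with $\dist(x_j,\Omega)\le Cr_j$. Set
\[
w_j(y):=r_j^{-1/2}w(x_j+r_jy),\qquad K_j:=\frac{K-x_j}{r_j},\qquad \Omega_j:=\frac{\Omega-x_j}{r_j}.
\]
Along a subsequence, $\Omega_j$ converges to a set $H$ that is either $\R^2$ or an open half-plane. In the second case $x_j\to x_0\in\Gamma$, the line $\partial H$ is parallel to the tangent of $\Gamma$ at $x_0$, and $\partial\Omega_j\to\partial H$ locally in $C^2$.

The rescaled data $g_j(y):=r_j^{-1/2}(g(x_j+r_jy)-g(x_j))$ tend to $0$ in $C^2_{\loc}$. Suppose that $(z_j,L_j)$ agree with $(w_j,K_j)$ outside a fixed compact set $M$, have bounded energy in $M$, and satisfy $L_j\subset\overline{\Omega_j}$ and $z_j=0$ off $\overline{\Omega_j}$. Minimality then gives
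\begin{equation}\label{eq:minj}
\G(w_j,K_j;M)\le\G(z_j,L_j;M)+o(1).
\end{equation}

\begin{definition}
Let $F\subset\overline H$ be closed, and let $v\in H^1_{\loc}(\R^2\setminus F;\R^2)$ vanish off $\overline H$. A \emph{competitor} in a compact set $M$ is a pair $(z,L)$ with the same properties that agrees with $(v,F)$ outside $M$. It is \emph{separating} if any two points outside $F\cup M$ that lie in different components of $\R^2\setminus F$ also lie in different components of $\R^2\setminus L$.
\end{definition}

When $H$ is a half-plane, $U_0$ denotes the component of $\R^2\setminus F$ containing $\R^2\setminus\overline H$. All other components are contained in $H$.

\begin{proposition}[Boundary compactness]\label{prop:compact}
Every blow-up sequence has a subsequence converging to a pair $(v,F)$ as above, in the following sense.
\begin{enumerate}[label=$(\arabic*)$]
\item $K_j\to F$ locally in the Hausdorff sense. For each component $U$ of $\R^2\setminus F$ there are rigid motions $a_j^U$, with $a_j^{U_0}=0$, such that $w_j-a_j^U\to v$ in $H^1_{\loc}(U)$ and in $C^1_{\loc}(U\cap H)$. The limit solves $\operatorname{div}\C e(v)=0$ in $H\setminus F$ and is $C^1$ up to $\partial H\setminus F$. There, the inner boundary values of $\nabla v$ are locally uniform limits of those of $\nabla w_j$ on $\partial\Omega_j$.

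\item $\HH\llcorner K_j\rightharpoonup\HH\llcorner F$ and $e(w_j)\to e(v)$ in $L^2_{\loc}(\R^2)$. Moreover, $cr\le\HH(F\cap B_r(p))\le Cr$ for $p\in F$ and $r>0$.

\item $\G(v,F;M)\le\G(z,L;M)$ for every separating competitor in $M$. If all $a_j^U$ vanish, this holds for every competitor.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: convergence away from the crack.}
Extract a subsequence with $K_j\to F$ and $\HH\llcorner K_j\rightharpoonup\lambda$. By \eqref{eq:upper} and Theorem~\ref{thm:known}(a), the support of $\lambda$ is $F$, and $cr\le\lambda(B_r(p))\le Cr$ for $p\in F$. Hence $\lambda$ is comparable to $\HH\llcorner F$, and $|F|=0$.

Exhaust each component $U$ by connected Lipschitz domains. Korn's inequality gives rigid motions for which $w_j-a_j^U$ is bounded in $H^1_{\loc}(U)$. In $U_0$ they can be taken to be zero, because $w_j$ vanishes on a fixed disc there. We have $\operatorname{div}\C e(w_j+g_j)=0$ in $\Omega_j\setminus K_j$ and $w_j=0$ on $\partial\Omega_j\setminus K_j$. Schauder estimates bound $w_j-a_j^U$ in $C^{1,1/2}(V\cap\overline{\Omega_j})$ for every $V\Subset U$. This proves (1).

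\step{Step 2: lower semicontinuity of length.}
We claim that $\lambda\ge\HH\llcorner F$. In $H$ this is Theorem~\ref{thm:known}(b), applied to $(w_j+g_j,K_j)$. Suppose now that $H=\{y_2>0\}$.

At $\HH$-almost every $p\in F\cap\partial H$, the measures $\lambda\llcorner H$ and $|e(v)|^2dy$ have zero one-dimensional density. Also, the rescalings of $\lambda$ about $p$ converge to $\vartheta\,\HH\llcorner\partial H$, where $\vartheta>0$ is the density of $\lambda\llcorner\partial H$ at $p$. We must show that $\vartheta\ge1$. Use centers $x_j+r_jp$ and radii $r_j\rho$, and let $\rho\to0$ slowly. This diagonal procedure gives a new blow-up sequence, written with the same letters, for which
\[
K_j\to\partial H,\qquad \HH\llcorner K_j\rightharpoonup\vartheta\,\HH\llcorner\partial H,\qquad
w_j-a_j\to0\ \text{ in }C^1_{\loc}(H),
\]
with rigid motions $a_j$.

Suppose that $a_j\to0$ along a subsequence. In $\mathcal R=[-1,1]\times[-2\delta,2\delta]$ replace $w_j$ by $\chi(y_2)w_j$, where $\chi=0$ for $y_2\le\delta$ and $\chi=1$ for $y_2\ge2\delta$. Replace $K_j\cap\mathcal R$ by the parts of the vertical sides of $\mathcal R$ in $\overline{\Omega_j}$. Then \eqref{eq:minj} gives $2\vartheta\le8\delta$, which is false for small $\delta$.

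Hence $|a_j|\ge c>0$, and we may assume that $a_j/|a_j|$ converges to a non-zero rigid motion $b$. Choose a point of $\partial H$ where $b\ne0$. Choose a unit vector $\xi$, as close to $e_2$ as we wish, and a compact interval $I\subset\partial H$ around that point on which $b\cdot\xi\ne0$. For $y\in I$, consider the segment $S_y=\{y+t\xi:|t|\le\delta\}$. The function $a_j\cdot\xi$ is constant on $S_y$. For large $j$, therefore, $w_j\cdot\xi$ vanishes at the lower end of $S_y$ and has modulus at least $m$ at the upper end, with $m>0$ independent of $y$ and $\delta$. If $S_y$ misses $K_j$, then
\[
\int_{S_y}|e(w_j)|^2\,d\HH\ge\frac{m^2}{2\delta}.
\]
By \eqref{eq:upper} and Fubini's theorem, such $y$ form a set of length at most $C\delta$. Projecting along $\xi$ gives
\[
\HH\Bigl(K_j\cap\bigcup_{y\in I}S_y\Bigr)\ge\xi_2\,(|I|-C\delta).
\]
Let $j\to\infty$ and then $\delta\to0$ to obtain $\vartheta\ge\xi_2$. The claim follows.

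\step{Step 3: transfer of competitors.}
Return to the original sequence. Let $(z,L)$ be a separating competitor in $M$ with locally finite energy. Choose $s$ such that $M\subset B_s$ and $F\cap\partial B_s$ is finite. After moving $x_j$ by $o(r_j)$, which does not affect the limit, we have $\overline H\cap B_{2s}\subset\overline{\Omega_j}$.

Let $Z$ be the union of the closed discs of radius $\eps$ centered on $F\cap\partial B_s$. Choose $\delta$ so small that the annulus $A=\overline{B_s}\setminus B_{s-\delta}$ misses $M$ and $F\cap A\subset\Int Z$. Then $K_j\cap A\subset\Int Z$ for large $j$.

If $V$ is a component of $\R^2\setminus L$, then $V\setminus M$ is empty or lies in a single component $U$ of $\R^2\setminus F$. Define $\alpha_j=0$ on $V$ in the first case and $\alpha_j=a_j^U$ in the second. Note that $\alpha_j=0$ off $\overline H$. Take a cutoff $\eta$ equal to $0$ near $\overline{B_{s-\delta}}$ and to $1$ near $\R^2\setminus B_s$. Set $z_j=0$ in $Z$, and
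\begin{align*}
z_j&:=\eta w_j+(1-\eta)(z+\alpha_j)\quad\text{outside }Z,\\
L_j&:=\Bigl(\bigl[(L\cap B_s)\cup(K_j\setminus B_s)\bigr]\setminus Z\Bigr)\cup\bigl(\partial Z\cap\overline{\Omega_j}\bigr).
\end{align*}
This pair is admissible in \eqref{eq:minj}. On $U\cap A\setminus Z$ we have $z_j=v+a_j^U+\eta(w_j-a_j^U-v)$, and only finitely many $U$ meet $A\setminus Z$. So $e(z_j)\to e(v)$ in $L^2(A\setminus Z)$ by (1). Letting $j\to\infty$ and then $\eps\to0$ gives
\[
\limsup_j\G(w_j,K_j;B_s)\le\G(z,L;B_s).
\]
If all $a_j^U$ vanish, take $\alpha_j=0$; separation is then not needed.

Both terms of the energy are lower semicontinuous on open sets, by Steps 1 and 2. This proves (3). The choice $(z,L)=(v,F)$ shows that each term converges on $B_s$, and $s$ can be arbitrarily large. This proves (2).
\end{proof}

\subsection{Components of a blow-up limit}

Let $(v,F)$ be a limit given by Proposition~\ref{prop:compact}. Call $p\in F$ \emph{flat} if, as $\rho\to0$,
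\[
\frac1\rho\int_{B_\rho(p)}|e(v)|^2\to0
\qquad\text{and}\qquad
\HH\llcorner\frac{F-p}{\rho}\rightharpoonup\HH\llcorner\ell
\]
for a line $\ell$. The lower density bound then gives $(F-p)/\rho\to\ell$ locally in the Hausdorff sense. By the standard density theorems, almost every point of a rectifiable subset of $F$ is flat.

\begin{lemma}[Stress-free components are convex]\label{lem:convex}
If $e(v)=0$ in a component $U$ of $\R^2\setminus F$, then $U$ is convex.
\end{lemma}

\begin{proof}
Suppose not. Since $U$ is polygonally connected, there are points $p,m,q$ with $[p,m]\cup[m,q]\subset U$ and $[p,q]\not\subset U$. Let $\Delta$ be the closed triangle with these vertices. After moving $p$ and $q$ slightly away from $m$, the interior of $\Delta$ contains a closed disc $B'$ centered on $F$.

The set $F\cap B'$ has positive finite length. Its orthogonal projection onto almost every line has strictly smaller length. This follows from the area formula for the rectifiable part and from Besicovitch's projection theorem~\cite[Theorem~18.1]{Mat} for the purely unrectifiable part. Perturb $q$ so that the projection $\pi$ onto the line through $p$ and $q$ has this property.

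A perpendicular segment starting from a point of $[p,q]\setminus U$ crosses $\Delta$ and ends in $U$. It therefore meets $F\cap\Delta$. Consequently,
\[
\HH([p,q]\setminus U)\le\HH(\pi(F\cap\Delta))<\HH(F\cap\Delta).
\]
Put $L=(F\setminus\Delta)\cup([p,q]\setminus U)$. Let $z$ equal the rigid motion $v|_U$ on $U\cup\Delta$, and $v$ elsewhere. The complement of $L$ is the disjoint union of the open sets $U\cup\Int\Delta$ and $U'\setminus\Delta$, where $U'$ ranges over the other components. So the separation condition holds. The boundary constraint also holds: if $U=U_0$, the rigid motion is zero and $[p,q]\setminus U\subset\overline H$, and otherwise $\Delta\subset H$. This competitor has smaller energy, a contradiction.
\end{proof}

\begin{lemma}[No thin components]\label{lem:thick}
Every component $U$ of $\R^2\setminus F$ contains arbitrarily large discs.
\end{lemma}

\begin{proof}
We may assume that $U\subset H$.

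\step{Step 1: $U$ is unbounded.}
Otherwise, replacing $v$ by $0$ in $U$ shows that $e(v)=0$ there, so $U$ is convex. Choose a flat point of $F$ on $\partial U\cap H$ at which $\partial U$ is differentiable. Take it as the origin, with horizontal tangent and $U$ below. For small $\rho$, let
\[
\mathcal R=[-\rho,\rho]\times[-\rho/4,\rho/4]\subset H,
\qquad \mathcal R^+=\mathcal R\cap\{y_2\ge\rho/8\}.
\]
The bottom side of $\mathcal R$ lies in $U$, and $\mathcal R^+$ lies in another component $U'$. Thus $\HH(F\cap\mathcal R)\ge2\rho$. Korn's inequality gives a rigid motion $a$ with $\int_{\mathcal R^+}|v-a|^2=o(\rho^3)$.

Let $z=a$ in $U\setminus\mathcal R$ and $z=a+\chi(y_2)(v-a)$ in $\mathcal R$, where $\chi$ increases linearly from $0$ to $1$ on $[\rho/8,\rho/4]$ and vanishes below. Replace $F\cap\mathcal R$ by the vertical sides of $\mathcal R$. Only $U$ and $U'$ become connected, so this is a separating competitor in $\overline U\cup\mathcal R$. It saves at least $2\rho$ and costs $\rho+o(\rho)$, a contradiction.

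\step{Step 2: $\dist(\cdot,F)$ is unbounded on $U$.}
Suppose that it is bounded. Take $0\in U$, and set $U_k=U/k$ and $F_k=F/k$. Each $F_k$ comes from a blow-up sequence with radii $kr_j$. By a diagonal argument and Proposition~\ref{prop:compact}, along a subsequence
\[
F_k\to F',\qquad\HH\llcorner F_k\rightharpoonup\HH\llcorner F',
\]
where $F'$ is the crack of another blow-up limit. On bounded sets, $U_k$ lies within $o(1)$ of $F'$.

Choose paths $P_k\subset U_k\cap\overline{B_1}$ from $0$ to $\partial B_1$. They subconverge to a continuum $P\subset F'$ of positive finite length. Such a continuum is rectifiable, so it contains a flat point $p\ne0$ of $F'$. Take a small closed square centered at $p$, not containing $0$, of side $2\rho$, with two sides parallel to the tangent line, which we call horizontal. We can arrange that its top and bottom miss $F'$, and that its closed left and right halves each contain less than $3\rho/2$ of the length of $F'$.

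For large $k$, the top and bottom miss $U_k$. The path $P_k$ passes within $o(1)$ of $p$ and leaves the square. Along a subsequence it therefore crosses the same half, up to an error $o(1)$. Every vertical segment of that half which meets $P_k$ contains at least two points of $\partial U_k\subset F_k$. So that half contains at least $2\rho-o(1)$ of the length of $F_k$. This contradicts the convergence of the length measures.
\end{proof}

\subsection{Integrability of the full gradient}

\begin{proposition}[Morrey bound up to $\Gamma$]\label{prop:morrey}
For every compact $E\subset\Omega'$,
\begin{equation}\label{eq:morrey}
\int_{B_r(x)\setminus K}|\nabla w|^2\le Cr
\qquad\text{for }x\in K\cap E\text{ and small }r.
\end{equation}
In particular, $\nabla w\in L^2_{\loc}(\Omega')$.
\end{proposition}

\begin{proof}
Write $d(y)=\dist(y,K)$.

\step{Step 1: escape paths.}
There are $N$ and $\rho_0>0$ with the following property. Every $y$ in a fixed compact neighborhood of $E$ with $0<d(y)\le\rho_0$ can be joined to a point $y'$ with $d(y')\ge2d(y)$, by a path of length at most $Nd(y)$ on which $d\ge d(y)/N$.

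Indeed, suppose that this fails for $N=j$ at a point $x_j$ with $r_j:=d(x_j)\le1/j$, and blow up. Then $\dist(0,F)=1$. By Lemma~\ref{lem:thick}, a polygonal path in $\R^2\setminus F$ joins $0$ to a point at distance at least $3$ from $F$. Since $K_j\to F$, rescaling this path gives a contradiction.

Iterating gives points $y=y_0,y_1,\dots$ with
\[
2d(y_m)\le d(y_{m+1})\le(N+1)d(y_m),\qquad |y_m-y|\le Nd(y_m).
\]
After decreasing $\rho_0$, this can be continued from every $y\notin K$ close to $K\cap E$ until $d$ exceeds $\rho_0$.

\step{Step 2: comparison of averages.}
Set $B(y)=B_{d(y)/2}(y)$ and $A(y)=\fint_{B(y)}\nabla w$. Korn's inequality gives
\begin{equation}\label{eq:korn}
\fint_{B(y)}|\nabla w-A(y)|^2\le C\fint_{B(y)}|e(w)|^2.
\end{equation}
For a large constant $N'=N'(N)$, define
\begin{gather*}
S_i=\{2^{-i-1}<d\le2^{-i}\},\qquad S_i^*=\{2^{-i}/N'\le d\le N'2^{-i}\},\\
q_i(y)^2=4^i\int_{S_i^*\cap B_{N'2^{-i}}(y)}|e(w)|^2.
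\end{gather*}
Suppose that $y_m\in S_i$. Cover the path from $y_m$ to $y_{m+1}$ by a chain of boundedly many discs $B(\cdot)$ with substantial consecutive overlaps. Then \eqref{eq:korn} yields
\[
|A(y_m)-A(y_{m+1})|\le Cq_i(y).
\]
Each $S_i$ contains at most one $y_m$, and $q_i\le C2^{i/2}$ by \eqref{eq:upper}. The last point of the chain lies in a fixed compact subset of $\Omega'\setminus K$. Summation gives $|A(y)|\le Cd(y)^{-1/2}$.

Now let $x\in K\cap E$, $2r=2^{-k_0}$, and $y\in S_k\cap B_{2r}(x)$. Stop the chain when $d$ first exceeds $2r$, and use the preceding bound at that point. With \eqref{eq:korn}, we obtain
\begin{equation}\label{eq:chain}
\Theta(y):=\Bigl(\fint_{B(y)}|\nabla w|^2\Bigr)^{1/2}\le Cr^{-1/2}+C\sum_{i=k_0}^kq_i(y).
\end{equation}

\step{Step 3: summation.}
The two density bounds imply $|\{d\le t\}\cap B_s|\le Cts$ for $t\le s$ and small discs $B_s$. By Fubini's theorem,
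\[
\int_{S_k\cap B_{2r}(x)}q_i^2\le C2^{i-k}\eps_i,
\qquad \eps_i:=\int_{S_i^*\cap B_{Cr}(x)}|e(w)|^2,\qquad k_0\le i\le k.
\]
The sets $S_i^*$ have bounded overlap, so $\sum_i\eps_i\le Cr$. From \eqref{eq:chain} and Young's convolution inequality,
\[
\int_{B_{2r}(x)}\Theta^2\le Cr+C\sum_{k\ge k_0}\Bigl(\sum_{i=k_0}^k2^{(i-k)/2}\eps_i^{1/2}\Bigr)^2\le Cr.
\]
Finally, every $z\in B_r(x)\setminus K$ belongs to $B(y)$ for all $y\in B_{d(z)/4}(z)$. Another use of Fubini's theorem gives $\int_{B_r(x)}|\nabla w|^2\le C\int_{B_{2r}(x)}\Theta^2$.
\end{proof}

\section{The boundary stress measure of a cracked body}

\subsection{Energy--momentum tensor and inner variations}

Set $W(x,P):=Q\bigl(\frac12(P+P^T)+e(g)(x)\bigr)$, so that $W(x,\nabla w)=Q(e(u))$. With summation over repeated indices, define
\[
T_{ji}:=W(x,\nabla w)\delta_{ij}-W_{P_i^a}(x,\nabla w)\,\partial_jw^a.
\]
Proposition~\ref{prop:morrey} gives $T\in L^1_{\loc}(\Omega')$. Let $\tau$ be a unit approximate tangent to $K$.

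\begin{proposition}[First variation]\label{prop:variation}
Let $X\in C_c^\infty(\Omega';\R^2)$ and $\Phi_t=\mathrm{id}+tX$. The energy of
\[
(u_t,K_t):=\bigl(g+w\circ\Phi_t^{-1},\ \Phi_t(K)\bigr)
\]
is differentiable at $t=0$, with derivative
\begin{equation}\label{eq:variation}
\delta\G(X)=\int_{\Omega'}\bigl(T_{ji}\partial_iX_j+W_{x_j}(x,\nabla w)X_j\bigr)\,dx+\int_K\tau\cdot\partial_\tau X\,d\HH.
\end{equation}
If $X$ is supported in $\Omega$, then $\delta\G(X)=0$, and also
\begin{equation}\label{eq:interior}
\int_\Omega T^0:\nabla X\,dx+\int_K\tau\cdot\partial_\tau X\,d\HH=0,
\qquad T^0:=Q(e(u))I-2(\nabla u)^T\C e(u).
\end{equation}
\end{proposition}

\begin{proof}
After a change of variables, the energy equals
\[
\int_{\Omega'}W\bigl(\Phi_t,\nabla w\,(D\Phi_t)^{-1}\bigr)\det D\Phi_t\,dx+\int_K|D\Phi_t\,\tau|\,d\HH.
\]
The difference quotients of the bulk integrand are supported in $\operatorname{spt}X$ and bounded by $C(1+|\nabla w|^2)$. Dominated convergence gives \eqref{eq:variation}. For $X$ supported in $\Omega$, both signs of $t$ are admissible, so the derivative vanishes. The same computation for $u\circ\Phi_t^{-1}$ gives \eqref{eq:interior}.
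\end{proof}

\subsection{The one-sided measure}

Fix $x_0\in\Gamma$. Choose coordinates centered at $x_0$ and a disc $B\Subset\Omega'$ about $x_0$ such that
\begin{equation}\label{eq:coords}
\Omega\cap B=\{x_2>h(x_1)\}\cap B,\qquad h(0)=h'(0)=0,\qquad|h'|\le1.
\end{equation}
Let $n$ be the inner unit normal to $\Gamma$. On $\Gamma\setminus K$, the function $w$ is $C^1$ from inside $\Omega$, and $\nabla w$ denotes its inner boundary value.

\begin{proposition}[Boundary stress measure]\label{prop:stress}
There is a non-negative Radon measure $\mu$ on $B$, concentrated on $\Gamma$, such that
\[
\int\zeta\,d\mu=\delta\G(\zeta e_2)\qquad\text{for all }\zeta\in C_c^\infty(B).
\]
Away from the crack,
\begin{equation}\label{eq:density}
\mu\llcorner(B\setminus K)=n_2\,Q(e(w))\,\HH\llcorner(\Gamma\cap B\setminus K).
\end{equation}
Consequently, \eqref{eq:key} holds.
\end{proposition}

\begin{proof}
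\emph{Step 1: positivity.}
Let $X=\zeta e_2$ with $\zeta\ge0$, and let $t>0$ be small. Then $\Phi_t$ moves points upwards, so $\Phi_t(\overline\Omega)\subset\overline\Omega$. Hence $K_t\subset\Omega\cup\Gamma$, and $w\circ\Phi_t^{-1}$ vanishes outside $\overline\Omega$. Thus $(u_t,K_t)\in\mathcal A_g$, and $\delta\G(\zeta e_2)\ge0$. A non-negative distribution is a Radon measure. It vanishes off $\Gamma$, since there both signs of $t$ are admissible.

\step{Step 2: density on the attached boundary.}
By Step 1, $\partial_iT_{2i}=W_{x_2}$ in $B\setminus(K\cup\Gamma)$. The tensor $T$ is continuous up to $\Gamma\setminus K$ from each side. For $\zeta$ supported in $B\setminus K$, the divergence theorem gives
\[
\delta\G(\zeta e_2)=\int_\Gamma\zeta\,(T^{\mathrm{out}}n-T^{\mathrm{in}}n)\cdot e_2\,d\HH.
\]
Outside $\overline\Omega$ we have $T=Q(e(g))I$. Since $w=0$ on $\Gamma\setminus K$, its inner gradient there has the form $b\otimes n$. Therefore $T^{\mathrm{in}}n=(W-W_P:\nabla w)\,n$. Finally,
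\[
Q(e(g))-Q(e(g)+e(w))+2\C\bigl(e(g)+e(w)\bigr):e(w)=Q(e(w)).
\]
This proves \eqref{eq:density}.

\step{Step 3: finiteness.}
The symmetric part of $b\otimes n$ has squared norm at least $|b|^2/2$, and $n_2\ge1/\sqrt2$. The density in \eqref{eq:density} is thus at least $c|\nabla w|^2$. Since $\mu$ is finite on compact sets, a finite covering gives \eqref{eq:key}.
\end{proof}

\subsection{Scaling and vanishing of the Cauchy data}

\begin{lemma}\label{lem:cauchy}
Let $(v,F)$ be a blow-up limit for which $H$ is a half-plane. Then $\nabla v=0$ on $\partial H\setminus F$.
\end{lemma}

\begin{proof}
For every $R>0$, a change of variables gives
\[
\int_{B_R\cap\partial\Omega_j\setminus K_j}|\nabla w_j|^2\,d\HH
=\int_{B_{Rr_j}(x_j)\cap\Gamma\setminus K}|\nabla w|^2\,d\HH.
\]
The right side tends to zero, by \eqref{eq:key} and absolute continuity of the integral. Proposition~\ref{prop:compact}(1) completes the proof.
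\end{proof}

\begin{remark}[Why the plane is critical]
In dimension $N$, the right side above would carry the factor $r_j^{2-N}$. For cracks, dimension two plays the role that dimension three plays in~\cite{DFWW}. We use small scales where that paper uses large ones. Absolute continuity is uniform in the center, so the points $x_j$ may move.
\end{remark}

\section{Rigidity and proof of the main theorem}

We first classify the boundary blow-ups. We then show that flatness persists at scales smaller than the distance to $\Gamma$. These two facts make the crack a Lipschitz graph, and comparison arguments give the remaining regularity.

\subsection{Liouville rigidity in the half-plane}

\begin{proposition}[Classification of boundary blow-ups]\label{prop:liouville}
Let $(v,F)$ be a blow-up limit for which $H$ is a half-plane. Then $e(v)=0$, and $F$ is either empty or a line parallel to $\partial H$.
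\end{proposition}

\begin{proof}
\emph{Step 1: unique continuation.}
By Lemma~\ref{lem:cauchy}, $v$ is $C^1$ across $\partial H\setminus F$. It is therefore a weak solution of $\operatorname{div}\C e(v)=0$ in all of $U_0$. This system is elliptic with constant coefficients, so $v$ is analytic in $U_0$. Since $v$ vanishes outside $\overline H$, it vanishes throughout $U_0$.

\step{Step 2: the shape of the attached component.}
By Lemma~\ref{lem:convex}, $U_0$ is convex. It contains a half-plane, so it is either $\R^2$ or a parallel half-plane. In the first case we are done. In the second, choose coordinates with $U_0=\{y_2<0\}$. Then $\{y_2=0\}\subset F$.

\step{Step 3: nothing lies beyond the line.}
Let $\Delta$ be the closed triangle with vertices $(\pm R,0)$ and $(0,t)$. Replace $v$ by $0$ in $\Delta$, and replace $F\cap\Delta$ by the two upper sides of $\Delta$. This adds the triangle to $U_0$ and gives a separating competitor. Hence
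\[
\G(v,F;\Int\Delta)\le2\sqrt{R^2+t^2}-2R\le\frac{t^2}{R}.
\]
Take $t=R^{1/4}$ and let $R\to\infty$. The triangles exhaust the upper half-plane, so $\G(v,F;\{y_2>0\})=0$. By the lower density bound, $F$ has no point there.
\end{proof}

\subsection{Energy decay and propagation of flatness}

\begin{lemma}[Decay at a flat traction-free arc]\label{lem:decay}
There are $\theta\in(0,1/16]$ and $\eps_1>0$, depending only on $\C$, with the following property. Let $\Sigma\subset B_r\cap\{|y_2|\le\eps_1r\}$ be a single arc, locally a Lipschitz graph, which divides $B_r$ into two components and separates $\{y_2>\eps_1r\}$ from $\{y_2<-\eps_1r\}$. Let $D$ be one of the components. Suppose that $z\in H^1_{\loc}(D;\R^2)$, $\nabla z\in L^2(D)$, and
\[
\int_D\C e(z):e(\varphi)=0\qquad\text{for all }\varphi\in C_c^\infty(B_r;\R^2).
\]
Then
\[
\int_{D\cap B_{\theta r}}Q(e(z))\le\theta^{3/2}\int_DQ(e(z)).
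\]
\end{lemma}

\begin{proof}
Take $r=1$ and let $D$ be the upper component. The field $\mathbf 1_D\,\C e(z)$ is symmetric and divergence free in $B_1$. It therefore equals $\cof D^2\phi$ for some $\phi\in H^2(B_1)$. After subtracting an affine function, $\phi=0$ off $D$. On symmetric matrices put $\langle M,M'\rangle=\C^{-1}\cof M:\cof M'$, with norm $\|\cdot\|$. Then $\|D^2\phi\|^2=\mathbf 1_DQ(e(z))$.

Let $\psi\in H^2(B_1)$ have compact support and vanish off $D$. Extend $z$ across $\Sigma$ as an $H^1$ function near $\operatorname{spt}\psi$. Since $\cof D^2\psi$ is symmetric and divergence free,
\begin{equation}\label{eq:plate}
\int_{B_1}\langle D^2\phi,D^2\psi\rangle=\int_{B_1}e(z):\cof D^2\psi=0.
\end{equation}

Consider a sequence of such configurations in strips of half-widths $\delta_j\to0$, normalized by $\int_{B_1}\|D^2\phi_j\|^2=1$. A subsequence converges weakly in $H^2$ to a function $\phi$ that vanishes in the lower half-disc. For a cutoff $\eta\ge0$, test \eqref{eq:plate} with $\eta\,(\phi_j-\phi(\cdot-\delta_je_2))$. The lower-order terms tend to zero by compact embedding, so $\phi_j\to\phi$ strongly in $H^2_{\loc}(B_1)$.

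The limit solves a constant-coefficient elliptic equation of fourth order in the upper half-disc, with zero Dirichlet data on the diameter. Boundary estimates give $\int_{B_\theta}\|D^2\phi\|^2\le C_0\theta^2$, where $C_0=C_0(\C)$. Fix $\theta\le1/16$ with $C_0\theta^2<\theta^{3/2}$. If no $\eps_1$ worked for this $\theta$, the strong convergence would give a contradiction.
\end{proof}

For $x\in K$ and a line $\ell$ through the origin, let $\beta_\ell(x,r)$ be the least $\eps$ such that $K\cap B_r(x)$ lies within $\eps r$ of $x+\ell$ and $(x+\ell)\cap B_r(x)$ lies within $\eps r$ of $K$. With $x$ fixed, write
\[
\omega(s):=\frac1s\int_{B_s(x)}Q(e(u)),\qquad \operatorname{ex}(s):=\frac{\HH(K\cap B_s(x))}{s}-2.
\]

\begin{lemma}[Flatness at all smaller scales]\label{lem:flat}
For every compact $E\subset\Omega'$ there are $\delta,C>0$ with the following property. Let $x\in K\cap E$, $r\le\delta$, and $B_r(x)\subset\Omega$. Suppose that $K$ coincides in $B_r(x)$ with a $C^1$ graph, that $\operatorname{ex}(r)\le1/8$, and that $\omega(r)\le\delta$. Then there is a line $\ell$ such that
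\[
\beta_\ell(x,s)\le C\omega(r)^{1/4}\qquad\text{for all }s\le r/2.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: length excess.}
Take $x=0$. Let $s\le r$ satisfy $\operatorname{ex}(s)\le1/8$ and $\omega(s)\le\delta$. Every circle $\partial B_\rho$ with $\rho<r$ meets $K$ at least twice. By the coarea inequality, the radii $\rho<s$ with three or more intersections have measure at most $s/8$. Moreover, $|T^0|\le C|e(u)||\nabla u|$, so \eqref{eq:morrey} gives
\[
\int_{B_s}|T^0|\le Cs\sqrt{\omega(s)}.
\]
We can thus choose $\rho\in(s/2,s)$ such that $\partial B_\rho$ meets $K$ at exactly two points $p,q$, both transversally, and $\int_{\partial B_\rho}|T^0|\le C\sqrt{\omega(s)}$. We also take $\rho$ to be a Lebesgue point of the circle integrals used below. Then $K\cap B_\rho$ is a single arc through $0$ joining $p$ to $q$.

In \eqref{eq:interior} take $X=\eta(|y|)(y-p)$, and let $\eta$ tend to the indicator of $[0,\rho)$. With $\tau_q$ the outward unit tangent at $q$, we obtain
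\begin{align*}
\HH(K\cap B_\rho)
&=\tau_q\cdot(q-p)+\int_{\partial B_\rho}(y-p)\cdot T^0\frac y\rho\,d\HH-\int_{B_\rho}\operatorname{tr}T^0\\
&\le|q-p|+C\rho\sqrt{\omega(s)}.
\end{align*}
The arc therefore lies in an ellipse with foci $p,q$ and width $C\rho\,\omega(s)^{1/4}$. It passes through $0$. For the line $\ell$ parallel to $q-p$, it follows that
\begin{equation}\label{eq:onescale}
\operatorname{ex}(\rho)\le C\omega(s)^{1/2},\qquad\beta_\ell(0,\rho)\le C\omega(s)^{1/4}.
\end{equation}

\step{Step 2: iteration.}
For small $\delta$, Lemma~\ref{lem:decay} applies on each side of the arc. Its weak equation follows by varying $u$ on that side only. Hence
\[
\omega(\theta\rho)\le\theta^{1/2}\omega(\rho)\le\tfrac12\omega(s).
\]
The annulus $B_\rho\setminus B_{\theta\rho}$ contains at least $2(1-\theta)\rho$ of the length of $K$. Thus $\operatorname{ex}(\theta\rho)\le\operatorname{ex}(\rho)/\theta\le1/8$ if $\delta$ is small. So Step 1 applies again with $\theta\rho$ in place of $s$.

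Starting from $s=r$, we obtain radii $\rho_k$ and lines $\ell_k$ with
\[
\rho_0>\frac r2,\qquad\frac\theta2\rho_k<\rho_{k+1}<\theta\rho_k,\qquad
\beta_{\ell_k}(0,\rho_k)\le C2^{-k/4}\omega(r)^{1/4}.
\]
The angle between $\ell_k$ and $\ell_{k+1}$ is at most $C2^{-k/4}\omega(r)^{1/4}$. These angles are summable, and the conclusion holds with $\ell=\ell_0$.
\end{proof}

\subsection{Exclusion of boundary singularities}

From now on, $x_0=0\in K\cap\Gamma$, and we use the coordinates \eqref{eq:coords}.

\begin{proposition}\label{prop:graph}
For every $\eps>0$, the set $K$ coincides near $0$ with the graph of an $\eps$-Lipschitz function $f\ge h$ defined on an open interval about $0$.
\end{proposition}

\begin{proof}
Write $\beta$ for the flatness with respect to the horizontal line. We first show that
\begin{equation}\label{eq:allflat}
\beta(x_j,s_j)\to0\qquad\text{whenever }K\ni x_j\to0\text{ and }s_j\to0.
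\end{equation}
It suffices to prove this along a subsequence of any given sequence.

\step{Step 1: scales that see the boundary.}
Blow up at $x_j$ with radii $r_j=\max\{s_j,\dist(x_j,\Gamma)\}$. Then $H$ is a half-plane with horizontal boundary, and $0\in F$. By Proposition~\ref{prop:liouville}, $F=\{y_2=0\}$ and $e(v)=0$. If $s_j/r_j$ stays away from zero, \eqref{eq:allflat} follows. We may therefore assume that $s_j/r_j\to0$. Then $r_j=\dist(x_j,\Gamma)$ and $B_1\subset\Omega_j$.

\step{Step 2: the opening is large.}
In the lower half-plane, $w_j\to0$ in $H^1_{\loc}$. In the upper half-plane, $w_j-a_j\to0$ in $C^1_{\loc}$ for some rigid motions $a_j$. By \eqref{eq:morrey}, $\int_{B_R}|\nabla w_j|^2\le CR$ for each $R$ and large $j$. Thus $\limsup_j|\nabla a_j|^2\le C/R$ for every $R$, and we may replace $a_j$ by constant vectors $b_j$.

We claim that $|b_j|\to\infty$. Otherwise $b_j\to b$ along a subsequence. We may then take all rigid motions in Proposition~\ref{prop:compact} to be zero, with $v=b\,\mathbf 1_{\{y_2>0\}}$, and $(v,F)$ minimizes among all competitors. Remove the segment $I_R=(-R,R)\times\{0\}$ from $F$. In the upper half-plane, replace $v$ by $b\min\{1,\dist(y,I_R)/R\}$. This saves $2R$ and costs at most $C|b|^2$, a contradiction for large $R$.

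\step{Step 3: scales inside the body.}
We apply Theorem~\ref{thm:known}(c) to $(w_j+g_j,K_j)$ in $B_1$. The width of the strip tends to zero, and $e(w_j+g_j)\to0$ in $L^2(B_1)$. Korn's inequality on $D_j^\pm$, whose constants are uniform, shows that $a_j^-\to0$ and $a_j^+-b_j\to0$. So the hypotheses hold for large $j$, and $K_j$ is a $C^1$ graph in $B_\gamma$.

By Proposition~\ref{prop:compact}(2), both $\omega(\gamma r_j)$ and $\operatorname{ex}(\gamma r_j)$, taken at $x_j$, tend to zero. Lemma~\ref{lem:flat} gives lines $\ell_j$ with
\[
\sup_{s\le\gamma r_j/2}\beta_{\ell_j}(x_j,s)\to0.
\]
Since $K_j\to\{y_2=0\}$, these lines converge to the horizontal line. This proves \eqref{eq:allflat}.

\step{Step 4: the graph.}
We may assume that $\eps<1/2$. Choose $\rho$ such that $\beta(x,s)\le\eps/4$ for $x\in K\cap B_\rho$ and $s\le4\rho$. For $x,x'\in K\cap B_\rho$, the choice $s=2|x-x'|$ gives $|x_2-x_2'|\le\eps|x_1-x_1'|$. So $K\cap B_\rho$ is the graph of an $\eps$-Lipschitz function $f$ over a set $I\ni0$, and $I\cap[-\rho/2,\rho/2]$ is closed.

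Suppose that $I$ omits a point of $(-\rho/2,\rho/2)$. Then some $t\in I$ with $|t|<\rho/2$ is an endpoint of an interval missing $I$. At $x=(t,f(t))$ this gives $\beta(x,s)\ge1/2$ for small $s$, a contradiction. Finally, $f\ge h$ because $K\subset\overline\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $x_0\notin K$, the conclusion follows from linear boundary estimates. Let $x_0=0\in K$. Fix a small $\eps\le\eps_1$, depending only on $\C$ and chosen below. Take $r_0$ so small that, in $B_{10r_0}$, the crack is the graph of an $\eps$-Lipschitz function $f$ and $|h'|\le\eps$. For $x\in K\cap B_{r_0/2}$, set
\[
D_r^\pm:=B_r(x)\cap\{\pm(y_2-f(y_1))>0\},\qquad t:=f(x_1)-h(x_1).
\]
Then $0\le t\le\eps r_0$. The domains $D_r^\pm$ have uniform Korn constants, and $u\in H^1(D_r^\pm)$ by Proposition~\ref{prop:morrey}.

\step{Step 1: energy decay.}
The set $D_r^+$ lies in $\Omega$, and $u$ may be varied freely there up to the crack. Iterating Lemma~\ref{lem:decay} gives $\int_{D_r^+}|e(u)|^2\le Cr^{3/2}$.

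For the lower side, put $\psi(r)=\int_{D_r^-}|\nabla w|^2$, and suppose that $t/\eps\le r\le r_0$. In $D_r^-$, the function $w$ is supported in the layer between $\Gamma$ and $K$, whose thickness is at most $3\eps r$. Integration along vertical segments starting on $\Gamma$ gives
\[
\int_{D_r^-}|w|^2\le C\eps^2r^2\,\psi(2r).
\]
Let $\eta$ be a cutoff between $B_{r/2}(x)$ and $B_r(x)$. The variation $\eta^2w\,\mathbf 1_{D_r^-}$ is admissible, and it yields
\[
\int_{D_{r/2}^-}|e(w)|^2\le\frac C{r^2}\int_{D_r^-}|w|^2+Cr^2\|e(g)\|_{L^\infty(\Omega')}^2.
\]
Since $w$ vanishes on a fixed portion of $D_{r/2}^-$, Korn's inequality now gives
\[
\psi(r/2)\le C_1\eps^2\,\psi(2r)+Cr^2,\qquad C_1=C_1(\C).
\]
Choose $\eps$ with $C_1\eps^2\le1/32$. Iteration gives $\psi(r)\le Cr^2$ for $r\ge t/\eps$. As $\psi$ is monotone and $\eps$ is now fixed,
\begin{equation}\label{eq:layer}
\psi(r)\le Cr^2\qquad\text{for }t/2\le r\le r_0.
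\end{equation}
For $r\le t/2$ the disc $B_r(x)$ lies in $\Omega$, so Lemma~\ref{lem:decay} applies on the lower side as well. Altogether,
\begin{equation}\label{eq:decay}
\int_{B_r(x)}|e(u)|^2\le Cr^{3/2}\qquad\text{for }x\in K\cap B_{r_0/2},\ r\le r_0.
\end{equation}

\step{Step 2: $f$ is of class $C^{1,1/4}$.}
Let $r\le r_0/4$ and $I=[x_1-r,x_1+r]$. Let $l$ be the affine function agreeing with $f$ at the endpoints of $I$. Put $\tilde f=\max\{l,h\}$ on $I$ and $\tilde f=f$ elsewhere.

On each side of $K$, subtract a rigid motion using Korn's inequality, reflect vertically across the graph, and add the rigid motion back. This gives $u^\pm\in H^1(B_{2r}(x))$ with $u^\pm=u$ in $D_{2r}^\pm$ and, by \eqref{eq:decay},
\[
\int_{B_{2r}(x)}|e(u^\pm)|^2\le Cr^{3/2}.
\]
Use the graph of $\tilde f$ as a crack, with $u^+$ above it and $u^-$ below it. This pair differs from $(u,K)$ only between the two graphs. That region lies in $\overline\Omega$, so the pair is admissible. Hence
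\[
\int_I\sqrt{1+f'^2}\le\int_I\sqrt{1+\tilde f'^2}+Cr^{3/2}.
\]
If $\tilde f\ne l$ on $I$, then $h-l$ has an interior maximum, and so $|h'-l'|\le Cr$ on $I$. In every case we may replace $\tilde f$ by $l$ on the right, with error $Cr^2$. Since $l'$ is the mean of $f'$, uniform convexity gives
\[
\fint_I|f'-l'|^2\le Cr^{1/2}.
\]
Campanato's criterion shows that $f\in C^{1,1/4}$ near $0$.

\step{Step 3: the gradient is bounded.}
By Schauder estimates for the traction problem, $u$ is $C^{1,1/4}$ up to $K$ from above. Let $y$ be a point of the layer between $\Gamma$ and $K$. Take $x=(y_1,f(y_1))$, with corresponding thickness $t>0$. The disc $B_{t/4}(y)$ meets at most one of $K$ and $\Gamma$. The local gradient estimates and \eqref{eq:layer} give
\[
|\nabla u(y)|^2\le Ct^{-2}\psi(2t)+C\le C.
\]
So $\nabla u$ is bounded near $0$. Also, $u$ is $C^1$ up to $K$ from below wherever $f>h$.

\step{Step 4: $f$ is of class $C^{1,1}$.}
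Let $Q^\pm$ be the values of $Q(e(u))$ on the upper and lower faces of the crack. On $\{f>h\}$, take $X=\zeta e_2$ in \eqref{eq:interior} and integrate by parts on each side. The tractions vanish, so
\[
\Bigl(\frac{f'}{\sqrt{1+f'^2}}\Bigr)'=Q^--Q^+.
\]
By Step 3, $(f-h)'$ is Lipschitz with a uniform constant on each component of $\{f>h\}$. It is continuous, and it vanishes on $\{f=h\}$ because $f-h\ge0$. Hence it is Lipschitz near $0$. Thus $f\in C^{1,1}$ and $f'(0)=h'(0)=0$.
\end{proof}

\subsection{The curvature condition at contact points}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (2) follows by covering $\partial\Omega$ with finitely many small discs from Theorem~\ref{thm:main}.

For (1), keep the preceding coordinates, so that $\kappa(x_0)=h''(0)$. Let
\[
\zeta(x)=(r-|x_1|)_+\,\chi(x_2),
\]
where $\chi\ge0$ is a fixed cutoff with small support, equal to $1$ near $0$. Approximating the first factor by smooth functions, Proposition~\ref{prop:stress} gives $\delta\G(\zeta e_2)\ge0$. We evaluate \eqref{eq:variation} in four parts as $r\to0$.

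Above the crack, integration by parts gives $-\int(r-|x_1|)_+Q^+\,dx_1\le0$. Outside $\overline\Omega$, it gives $r^2Q(e(g)(0))+o(r^2)$. The layer between $\Gamma$ and $K$ has area $O(r^3)$ over $[-r,r]$, and the integrand is bounded there, so it contributes $O(r^3)$. The crack contributes
\[
-\int_{-r}^r\frac{f'\operatorname{sgn}x_1}{\sqrt{1+f'^2}}\,dx_1
=-f(r)-f(-r)+O(r^4)\le-h''(0)r^2+o(r^2),
\]
because $f\ge h$. Adding the four parts and dividing by $r^2$ gives $h''(0)\le Q(e(g)(0))$.

Finally, the minimum problem in $\Omega$ depends only on $g|_\Gamma$. If this trace is a rigid motion near $x_0$, we may choose $g$ with $e(g)(x_0)=0$. This gives the last assertion of (1).
\end{proof}

\begin{remark}[Where the Dirichlet condition is used]
The Dirichlet condition is essential at two points. It makes the density in \eqref{eq:density} control the whole gradient, so that vanishing stress gives vanishing Cauchy data. It also places a half-plane inside the stress-free component of each boundary blow-up. At a traction-free boundary the first implication fails, as pure bending shows, and the present argument does not apply.
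\end{remark}

\end{document}
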